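\documentclass[a4paper]{article}

\usepackage{amsmath, amsthm, amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{fact}[equation]{Fact}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\title{Generating the piecewise integral projective group of $\PML$}
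\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Mapping classes act on the sphere $\PML(S)$ by piecewise integral projective homeomorphisms. Thurston asked whether the group of all such homeomorphisms of a sphere is finitely generated.

We prove that the answer is the same for all spheres of dimension at least four, and so for all surfaces of complexity at least three. It is yes if and only if the smooth mapping class group of $S^4$ is finitely generated. The main step is unconditional: from the six-sphere onwards, each of these groups is generated by the previous one and finitely many further elements.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification 2020:} 20F65, 57Q15, 57R50, 57K20

\section{Introduction}

Train tracks give coordinates on the space $\ML(S)$ of measured laminations in which every change of chart is piecewise linear with integer coefficients. Mapping classes act by maps of the same kind, and so they act on the sphere $\PML(S)$ by \emph{piecewise integral projective} homeomorphisms \cite{Thurston}. This is what makes it possible to compute with them. Bell and Schleimer showed that simply iterating such a map can be exponentially slow \cite{BellSchleimer}, but there are now polynomial-time algorithms for its Nielsen--Thurston type and its invariant laminations \cite{BellWebb, Baroni, MSTY}.

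These algorithms treat a mapping class as a word in elementary piecewise linear moves. Thurston asked whether finitely many moves suffice to generate \emph{all} piecewise integral projective homeomorphisms of a sphere \cite{Thurston}. For the circle they do, as the orientation-preserving ones form Thompson's group $T$ \cite[Section~7]{CFP}. We know of no published answer in any higher dimension. We show that, for all but the smallest surfaces, this is a question about smooth four-dimensional topology:

\begin{theorem}
\label{thrm:main}
Suppose that $S$ is an orientable surface of genus $g$ with $p$ punctures and that $3g - 3 + p \geq 3$. The group of piecewise integral projective homeomorphisms of $\PML(S)$ is finitely generated if and only if $\pi_0 \Diff^+(S^4)$ is finitely generated.
\end{theorem}

We do not decide which alternative holds. The group $\pi_0 \Diff^+(S^4)$ was only recently proved to be non-trivial, by Kang, Park and Taniguchi \cite{KPT} following an announcement of Gabai, Gay and Hartman. As far as we know its finite generation is open.

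The surface matters only through the dimension of $\ML(S)$, so we work with the following groups.

\begin{definition}
Let $G_N$ be the group of homeomorphisms $g$ of $\RR^N$ for which there is a finite decomposition of $\RR^N$ into rational polyhedral cones, on each of which $g$ agrees with a matrix in $\GL(N, \ZZ)$. Let $P_N$ be defined in the same way using $\GL(N, \QQ)$. We regard $G_{N-1} < G_N$ and $P_{N-1} < P_N$ via $g \mapsto \id \times g$.
\end{definition}

Thus $G_N$ is the piecewise integral projective group of $S^{N-1}$. A superscript $+$ denotes the orientation-preserving subgroup.

\begin{theorem}
\label{thrm:general}
Suppose that $N \geq 3$.
\begin{enumerate}
\item If $N \neq 5, 6$ then $G_N$ is generated by $G_{N-1}$ and finitely many further elements.
\item If $N \geq 5$ then $G_N$ is finitely generated if and only if $\pi_0 \Diff^+(S^4)$ is.
\end{enumerate}
\end{theorem}

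The cases $N \leq 5$ are needed to start the induction. The substance of the theorem is in higher dimensions. There an element of $G_N$ can have singularities that cannot be deformed away, along strata of positive dimension, and we must show that these give no new obstruction.

After recalling some facts about fans in Section~\ref{sec:fans}, we show in Section~\ref{sec:suspensions} that it is enough to find normal generators. In Section~\ref{sec:rounding} we round rational maps to integral ones, with only a finitely generated ambiguity. This lets us deform maps continuously, and in Section~\ref{sec:smoothing} we use this freedom to remove all of their singularities except one. We prove the converse direction in Section~\ref{sec:lower_bounds} and finally return to surfaces in Section~\ref{sec:surfaces}.

Several of the ideas are borrowed. Section~\ref{sec:suspensions} uses compression in the manner of Epstein's simplicity argument \cite{Epstein}. The passage from shellings to bistellar moves in Section~\ref{sec:rounding} is Pachner's \cite{Pachner}. Section~\ref{sec:smoothing} is a conical version of Munkres' method of smoothing a homeomorphism one simplex at a time \cite{Munkres}; see \cite{CDV} for a recent version in low dimensions. The link between linear isotopies and diffeomorphisms of spheres goes back to Cairns and Kuiper \cite{Kuiper}.

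\section{Fans}
\label{sec:fans}

We identify a conical subset of $\RR^N$ with its trace on $S^{N-1}$. Words such as \emph{ball}, \emph{small} and \emph{neighbourhood} refer to this trace. \emph{Homogeneous} means positively homogeneous of degree one.

A \emph{fan} is a finite decomposition of $\RR^N$ into cones meeting along faces. Unless we say otherwise these are simplicial and rational. Its \emph{facets} and \emph{ridges} are its cones of dimension $N$ and $N-1$. It is \emph{unimodular} if the primitive generators of each facet form a basis of $\ZZ^N$. The \emph{Courant function} of a ray is linear on each cone, is one on the primitive generator of that ray, and is zero on all other rays. A \emph{blow-up} of a unimodular fan is its stellar subdivision at the sum of the primitive generators of a cone.

A fan is \emph{polytopal} if its facets are the domains of linearity of a convex function $h$. We write $h_\Delta$ for the linear form agreeing with $h$ on a facet $\Delta$. A subdivision $\Sigma'$ of $\Sigma$ is \emph{projective} if some continuous function is convex on each facet of $\Sigma$ and has the facets of $\Sigma'$ as its domains of linearity there. This property is preserved by homeomorphisms that are linear on the cones of $\Sigma$.

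\begin{fact}
\label{fct:fans}
\leavevmode
\begin{enumerate}
\item Stellar subdivisions are projective, and a projective subdivision of a polytopal fan is polytopal. Here the fans need not be simplicial or rational.
\item Every fan has a unimodular iterated stellar subdivision \cite[Section~2.6]{Fulton}.
\item Any two unimodular fans are joined by a sequence of blow-ups and their inverses in which every fan is a projective subdivision of one of the two. This is the weak factorisation theorem \cite{Morelli, Wlodarczyk}, in the form given in \cite[Section~2.7]{AKMW}.
\item Suppose that $\Sigma$ is polytopal and that $\zeta \in \RR^N$ is generic. Ordering the facets by decreasing $h_\Delta(\zeta)$ gives a \emph{shelling}: each facet after the first meets the union of the earlier ones in a non-empty union of ridges \cite{BruggesserMani}. We call this a \emph{line shelling}.
\end{enumerate}
\end{fact}

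Any facet can be made last in a line shelling. Hence removing any one open facet from a polytopal fan leaves a subfan that collapses to a single ray.

\begin{lemma}
\label{lem:polytopal}
Suppose that $p_1, \ldots, p_n$ are homeomorphisms of $\RR^N$ that are linear, with real coefficients, on each cone of a fan $\Sigma$. Then there is a fan $\Sigma'$ subdividing $\Sigma$ such that every $p_i \Sigma'$ is polytopal.
\end{lemma}

\begin{proof}
The hyperplanes spanned by the ridges of $p_i \Sigma$ cut $\RR^N$ into the domains of linearity of a convex function $h_i$. Let $\Sigma''$ be the common refinement of the preimages under $p_i$ of these decompositions. The function $\sum_j h_j \circ p_j \circ p_i^{-1}$ shows that $p_i \Sigma''$ is a projective subdivision of the $i$th decomposition, and so is polytopal. The same is then true for the barycentric subdivision of $\Sigma''$. For simplicial fans this is an open condition, so we may move each ray to a nearby rational ray in the same open cone of $\Sigma$.
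\end{proof}

If $K$ is an abstract simplicial complex with $n$ vertices then we write $|K| \subset \RR^n$ for the union of the orthants spanned by its simplices. A homogeneous, rational piecewise linear homeomorphism between conical polyhedra is \emph{integral} if it is a bijection on lattice points. For example, if $K'$ is the stellar subdivision of $K$ at $\sigma$ then there is a canonical integral homeomorphism
\[ j \colon |K'| \to |K| \]
sending the new vertex to the sum of the vertices of $\sigma$.

\begin{lemma}
\label{lem:disc}
\leavevmode
\begin{enumerate}
\item PL homeomorphic rational polyhedra are integrally homeomorphic.
\item An integral homeomorphism between the boundaries of two rational PL balls extends to an integral homeomorphism between the balls.
\item An integral homeomorphism between two rational PL $(N-1)$-balls in $S^{N-1}$ extends to an element of $G_N$.
\item Every $p \in P_N$ is a uniform limit on $S^{N-1}$ of elements of $G_N$ whose supports lie in the support of $p$.
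\end{enumerate}
\end{lemma}

\begin{proof}
Give the polyhedra unimodular triangulations. By the theorem of Alexander and Newman \cite{Lickorish} these are abstractly related by stellar subdivisions and their inverses, which gives (1). In particular a ball $B$ is integrally homeomorphic to $\RR_{\geq 0} \times \partial B$, which gives (2). The closed complement of a PL $(N-1)$-ball in $S^{N-1}$ is a ball \cite[Corollary~3.13]{RourkeSanderson} and so (3) follows from (2).

For (4), choose a fine fan on which $p$ is linear. Using (2) and induction on dimension, construct $g \in G_N$ with $g(\sigma) = p(\sigma)$ for every cone $\sigma$, taking $g$ to be the identity on those cones where $p$ is.
\end{proof}

\section{Suspensions}
\label{sec:suspensions}

From now on $N \geq 3$. A \emph{shear} is a map $(t, x) \mapsto (t + \phi(x), x)$ where $\phi \colon \RR^{N-1} \to \RR$ is linear with integer coefficients on each facet of some fan. Let $C_N < G_N$ be the subgroup generated by $\GL(N, \ZZ)$, by $G_{N-1}$ and by all shears.

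\begin{lemma}
\label{lem:one_shear}
The group $C_N$ is generated by $\GL(N, \ZZ)$, by $G_{N-1}$ and by a single shear.
\end{lemma}

\begin{proof}
Each $\phi$ is an integer combination of Courant functions of a unimodular fan. The star of a ray in such a fan is integrally homeomorphic to the product of $\RR_{\geq 0}$ and its link, with the Courant function as first coordinate. By Lemma~\ref{lem:disc}, any two such Courant functions therefore differ by an element of $G_{N-1}$. Hence their shears are conjugate under $G_{N-1}$.
\end{proof}

The aim of this section is the following.

\begin{proposition}
\label{prop:normal}
If $C_N \leq A \leq G_N$ then $A^+$ is a normal subgroup of $G_N$.
\end{proposition}

For an open cover $\calU$ of $S^{N-1}$, let $A_\calU$ be the subgroup generated by those elements of $A$ that are supported in a member of $\calU$.

\begin{lemma}
\label{lem:compress}
Suppose that $C_N \leq A$ and that $Z$ is a proper closed subset of $S^{N-1}$. Then some element of $A_\calU$ maps $Z$ into a member of $\calU$.
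\end{lemma}

\begin{proof}
Choose a unimodular polytopal fan so fine that some facet misses $Z$ and the closed star of each ray lies in a member of $\calU$. Then $Z$ lies in a subfan that collapses to a ray. So by induction it is enough to prove the following. Suppose that $X'$ is obtained from a subfan $X$ by an elementary collapse, removing a maximal cone $\tau$ and its free face $\sigma$. Then for any neighbourhood $W$ of $X'$ some element of $A_\calU$ maps $X$ into $W$. Let $m = \dim \sigma$, let $k = N - m$, and let $w$ be the generator of $\tau$ that is not in $\sigma$.

First suppose that $m \geq 2$. Choose lattice coordinates $(s, y) \in \RR^m \times \RR^k$ in which $\sigma$ is the positive orthant of $\RR^m$ and $w$ is the first basis vector of $\RR^k$. Put $r = \min_i s_i$. The map
\[ c(s, y) = (s_2 - s_1, \ldots, s_m - s_1, r, y) \]
lies in $C_N$, since $r = s_1 + \min(0, s_2 - s_1, \ldots, s_m - s_1)$. As $k + 1 \leq N - 1$, for each $u \in G_{k+1}$ acting on $(r, y)$ the map $\hat{u} = c^{-1} \circ (\id \times u) \circ c$ also lies in $C_N$.

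Let $T \subset \RR^k$ be the open Euclidean $\delta$-neighbourhood of the ray through $w$, and let $T_n$ be the part of $T$ where $y_1 > n$. Courant functions are Lipschitz. So if $\delta$ is small then all points with $r > 0$ and $y / r \in T$ lie in the open star of $\sigma$, which misses $X'$. If $y / r \in T_n$ then $x = (s, y)$ is within $O(r) = O(|x| / n)$ of the point $(s_1 - r, \ldots, s_m - r, y_1 w) \in X'$. So for large $n$ all such points lie in $W$.

There is a compactly supported rational piecewise affine homeomorphism of $T$ that maps the ray through $w$ into $T_n$. Apply Lemma~\ref{lem:disc}(4) to its homogenisation. We obtain $u \in G_{k+1}$ with the same two properties in the chart $y / r$. Then $\hat{u}$ is supported in the closed star of $\sigma$, fixes $X'$ and maps $\tau$ into $W$.

Now suppose that $m = 1$, so that $\tau$ is an arc meeting $X'$ only at $w$. Choose lattice coordinates $(z, x) \in \RR \times \RR^{N-1}$ with $\tau \subset \{z = 0\}$. Let $J \subset \tau$ be a closed subarc missing $w$ such that the rest of $\tau$ has closure in $W$. Cover $J$ by very small round balls of the sphere $\{z = 0\}$. By pushing the free end of $\tau$ along $J$ in small steps we find elements of $P_{N-1}$, each supported in one of these balls, whose product maps $\tau$ into $W$. By Lemma~\ref{lem:disc}(4) we may take them to lie in $G_{N-1}$.

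Let $u$ be one of them, supported in the ball $\Omega$, and let $v$ be a long lattice vector in $\Omega$. The map
\[ (z, x) \mapsto \bigl(z, \; |z| v + u(x - |z| v) \bigr) \]
extends $u$ and lies in $C_N$. It moves only points with $x \in \Omega$ and $|x| \geq |z| |v|$, and these are within $O(1 / |v|)$ of $\Omega$. So its support misses $X'$ and lies in a member of $\calU$. The product of these extensions maps $X$ into $W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Suppose that $g \in G_N$ is linear on a unimodular fan and that $\sigma$ is a non-zero cone of it. In suitable lattice coordinates on the source and on the target, $g$ agrees on the open star of $\sigma$ with a map
\begin{equation}
\label{eq:germ}
(s, y) \mapsto (s + \alpha(y), b(y))
\end{equation}
where $s \in \spn \sigma$, the map $\alpha$ is piecewise linear with integer coefficients and $b \in G_{N - \dim \sigma}$. This map lies in $C_N$. So there is an open cover $\calU$ such that on each member $g$ agrees with an element of $A$. It follows that $g A_\calU g^{-1} \leq A$.

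Suppose that the support $Z$ of $a \in A$ is not the whole sphere. Let $q \in A_\calU$ be given by Lemma~\ref{lem:compress}. Then $q a q^{-1} \in A_\calU$, so $a \in A_\calU$ and $g a g^{-1} \in A$.

It remains to see that such elements generate $A^+$. Every element of $A^+$ agrees with a matrix in $\SL(N, \ZZ)$ on some open set. This matrix is a product of elementary matrices $x \mapsto x \pm x_j e_i$. Finally, $x \mapsto x + x_j e_i$ is the product of $x \mapsto x + \max(0, x_j) e_i$ and $x \mapsto x + \min(0, x_j) e_i$, which lie in $C_N$ and are supported in half-spaces.
\end{proof}

\section{Rounding}
\label{sec:rounding}

We say that $p, q \in P_N^+$ are \emph{adjacent} if $(1 - t) p + t q$ is a homeomorphism for every $t \in [0, 1]$.

\begin{proposition}
\label{prop:rounding}
There is a finite set $Y \subset G_N^+$ such that, for the normal subgroup $R = \langle C_N, Y \rangle^+$ of $G_N$, there is a homomorphism $\chi \colon P_N^+ \to G_N^+ / R$ with the following properties.
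\begin{enumerate}
\item If $g \in G_N^+$ then $\chi(g) = gR$.
\item If $p \in P_{N-1}^+$ then $\chi(p)$ is trivial.
\item If $p$ and $q$ are adjacent then $\chi(p) = \chi(q)$.
\end{enumerate}
\end{proposition}

We construct $\chi$ by using a line shelling to parametrise the abstract complex of a fan. This complex has an integral structure even when the fan is not unimodular.

\subsection{From shellings to homeomorphisms}

For a fan $\Sigma$ we write $|\Sigma|$ for $|K|$, where $K$ is its underlying abstract complex. Let $\iota_\Sigma \colon |\Sigma| \to \RR^N$ send each vertex to the primitive generator of its ray. We use $\iota_\Sigma$ to orient $|\Sigma|$. It is integral when $\Sigma$ is unimodular.

Suppose that $\Delta_1, \ldots, \Delta_n$ is a shelling of $\Sigma$. Let $M_i = \Delta_1 \cup \cdots \cup \Delta_i$, which is a ball for $i < n$. Adding a new vertex $\infty$, we form the spheres
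\[ K_i = M_i \cup (\infty * \partial M_i) \quad \textrm{for $i < n$,} \qquad K_n = K. \]
Write $\Delta_i = \alpha_0 * \beta$ where $\Delta_i \cap M_{i-1} = \alpha_0 * \partial \beta$, and put $\alpha = \infty * \alpha_0$. Then $K_i$ is obtained from $K_{i-1}$ by replacing the ball
\[ B_i = \infty * (\Delta_i \cap M_{i-1}) = \alpha * \partial \beta \]
with $\partial \alpha * \beta$. The stellar subdivisions of these two balls, at $\alpha$ and at $\beta$ respectively, are both the cone on $\partial \alpha * \partial \beta$. This gives a canonical integral homeomorphism $|K_{i-1}| \to |K_i|$ which is the identity off the interior of $B_i$. We call it the \emph{move} of $\Delta_i$.

The sphere $K_1$ is the boundary of a simplex. So it is isomorphic to the complex of the unimodular fan $\Sigma_0$ with rays $e_1, \ldots, e_N$ and $-\sum e_i$. Composing such an isomorphism with all of the moves gives an integral homeomorphism
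\[ \psi \colon \RR^N \to |\Sigma|. \]
We choose the isomorphism so that $\psi$ preserves orientation. Two such choices differ by an element of $\SL(N, \ZZ)$.

A \emph{local automorphism} of a combinatorial sphere is an integral self-homeomorphism that is the identity off a subcomplex $B$ which is a ball. Its \emph{type} is its restriction to $B$, up to simplicial isomorphism. Transport it to $\RR^N$ by any integral homeomorphism. By Lemma~\ref{lem:disc}(3) we obtain an element of $G_N^+$ whose conjugacy class in $G_N$ depends only on the type.

In the next proof we meet finitely many types, and finitely many further elements of $G_N^+$, which we call \emph{exceptional}. Each is specified by a bounded number of moves and subdivisions on a complex with a bounded number of vertices, so their list depends only on $N$. Let $Y$ consist of the exceptional elements and one representative of each exceptional type. Then $R$ is normal by Proposition~\ref{prop:normal}, and so contains every local automorphism of exceptional type. We write $\psi \equiv \psi'$ when $\psi^{-1} \psi' \in R$.

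\begin{lemma}
\label{lem:psi}
Suppose that $\Sigma$ is a polytopal fan in $\RR^N$.
\begin{enumerate}
\item Up to $\equiv$, all line shellings of $\Sigma$ give the same map $\psi_\Sigma$.
\item If $\Sigma'$ is a stellar subdivision of $\Sigma$ then $j \psi_{\Sigma'} \equiv \psi_\Sigma$.
\item If $\Sigma$ is the product of the fan in $\RR$ and a polytopal fan in $\RR^{N-1}$, and $\psi$ comes from a line shelling of the latter, then $\psi_\Sigma \equiv \id \times \psi$.
\item If $\Sigma$ is unimodular then $\iota_\Sigma \psi_\Sigma \in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The possible functions $h$ form a convex set, and for fixed generic $\zeta$ the order is locally constant in $h$. So it is enough to fix $h$ and move $\zeta$ along a generic path. The forms $h_\Delta$ are the vertices of a convex polytope, so no three are collinear. Hence the order changes only by exchanging disjoint pairs of consecutive facets, and we may exchange these one pair at a time. So suppose that two shellings differ by exchanging consecutive facets $\Delta$ and $\Delta'$, and let $M$ be the union of the earlier facets.

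If $M$ is empty then the two maps $\psi$ differ by an exceptional element. If $\Delta$ and $\Delta'$ do not share a ridge then their moves take place in balls with disjoint interiors, and so commute. Otherwise $\Delta = D * a$ and $\Delta' = D * a'$ where the ridge $D$ is not in $M$. Let $I$ be the set of codimension-one faces $E$ of $D$ such that $E * a \subset M$. For such $E$ we have $E \subset \Delta' \cap M$, which is a union of ridges, and so $E * a' \subset M$. By symmetry the converse holds too. Thus, in either order, the two moves change only the subcomplex
\[ \infty * \{a, a'\} * \bigcup_{E \in I} E, \]
where $\{a, a'\}$ is a zero-sphere. As $I$ is non-empty the union is a ball or a sphere, and so this subcomplex is a ball. Hence the two orders differ by a local automorphism of exceptional type.

(2) Suppose that we subdivide at the cone $\sigma$. Subtracting a small multiple of the new Courant function from $h$ gives a convex function for $\Sigma'$. Using it, we obtain a line shelling of $\Sigma'$ that lists the pieces of $\Delta_1$, then the pieces of $\Delta_2$, and so on. The sphere $K'_i$ reached after the pieces of $\Delta_i$ is the stellar subdivision of $K_i$ at $\sigma$ if $\sigma \subset M_i$, and is $K_i$ otherwise. Let $j_i \colon |K'_i| \to |K_i|$ be the canonical map.

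The two parametrisations of $|K_1|$ differ by an exceptional element. For $i \geq 2$, use $j_{i-1}$ and $j_i$ to compare the move of $\Delta_i$ with the product of the moves of its pieces. Both are the identity off $B_i$. On $B_i$ both are determined by the position of $\sigma$ in $\alpha * \beta$ and the order of the pieces; they agree if $\sigma \not\subset \Delta_i$. So they differ by a local automorphism of exceptional type.

(3) Suppose that $\psi$ is defined by $h$ and $\zeta$, with spheres $K_i$. For $\Sigma$ use the function $|t| + h(x)$ and the vector $(\epsilon, \zeta)$ with $\epsilon$ small. The resulting shelling lists the two halves of $\RR \times \Delta_1$, then those of $\RR \times \Delta_2$, and so on. After $2i$ steps we reach the suspension $S^0 * K_i$. The two parametrisations of $|S^0 * K_1|$ differ by an exceptional element. Each later pair of moves is the identity off the ball $S^0 * B_i$, and so differs from the suspension of the move of $\Delta_i$ by a local automorphism of exceptional type.

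(4) For a blow-up we have $\iota_{\Sigma'} = \iota_\Sigma j$. So by (2) and Fact~\ref{fct:fans}(3) the coset $\iota_\Sigma \psi_\Sigma R$ is the same for all unimodular polytopal fans. We declare $\iota_{\Sigma_0} \psi_{\Sigma_0}$ to be exceptional.
\end{proof}

\subsection{The homomorphism}

\begin{proof}[Proof of Proposition~\ref{prop:rounding}]
Call a fan $\Sigma$ \emph{admissible} for $p \in P_N^+$ if $p$ is linear on its cones and both $\Sigma$ and $p\Sigma$ are polytopal. These exist by Lemma~\ref{lem:polytopal}. Let $p_* \colon |\Sigma| \to |p\Sigma|$ be the induced simplicial isomorphism, which is integral, and define
\[ \chi(p) = \psi_{p\Sigma}^{-1} \, p_* \, \psi_\Sigma \, R. \]
By Lemma~\ref{lem:psi}(2) this is unchanged by a stellar subdivision of $\Sigma$. Any two admissible fans can be made unimodular by stellar subdivisions and then joined as in Fact~\ref{fct:fans}(3). All of the fans involved are admissible by Fact~\ref{fct:fans}(1). Hence $\chi$ is well defined. Using a fan $\Sigma$ that is admissible for both $p$ and $qp$ we see that $\chi(qp) = \chi(q) \chi(p)$.

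If $g \in G_N^+$ and $\Sigma$ is unimodular then so is $g\Sigma$, and $\iota_{g\Sigma} \, g_* = g \, \iota_\Sigma$. So (1) follows from Lemma~\ref{lem:psi}(4). If $p \in P_{N-1}^+$ then by Lemma~\ref{lem:psi}(3) the coset $\chi(p)$ is represented by an element of $G_{N-1}^+ \leq R$, which gives (2).

For (3), the maps $p_t = (1 - t) p + t q$ are all linear on a single fan. Fix a real $t_0 \in [0, 1]$. By Lemma~\ref{lem:polytopal} there is a subdivision $\Sigma$ such that $\Sigma$ and $p_{t_0} \Sigma$ are polytopal. For $t$ near $t_0$ the fans $p_t \Sigma$ are polytopal and have a line shelling in common. So $\chi(p_t)$ is the same for all rational $t$ near $t_0$, and (3) follows by compactness.
\end{proof}

We will also need the following in Section~\ref{sec:lower_bounds}.

\begin{lemma}
\label{lem:image}
Suppose that $\mu$ is a homomorphism from $P_N^+$ to an abelian group which takes equal values on adjacent maps. Then $\mu(G_N^+) = \mu(P_N^+)$.
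\end{lemma}

\begin{proof}
Suppose that $\Sigma'$ is a stellar subdivision of a polytopal fan $\Sigma$. The map $\iota_{\Sigma'} j^{-1} \iota_\Sigma^{-1}$ only moves the new vertex within its open cone of $\Sigma$, and so is adjacent to the identity. Hence, modulo $\mu(G_N^+)$, the value $\mu(\iota_\Sigma \psi_\Sigma)$ is unchanged by stellar subdivision. By Fact~\ref{fct:fans}(2) it therefore lies in $\mu(G_N^+)$. Now $p \in P_N^+$ is adjacent to
\[ \iota_{p\Sigma} \, p_* \, \iota_\Sigma^{-1} = (\iota_{p\Sigma} \psi_{p\Sigma}) (\psi_{p\Sigma}^{-1} \, p_* \, \psi_\Sigma) (\iota_\Sigma \psi_\Sigma)^{-1} \]
since the two differ only by rescaling along the rays. The middle factor lies in $G_N^+$.
\end{proof}

\section{Smoothing}
\label{sec:smoothing}

Let $\calM_d = \pi_0 \Diff^+(S^d)$. Let $\calH_k$ be the group of homogeneous homeomorphisms of $\RR^k$ that are diffeomorphisms away from the origin. It deformation retracts onto $\Diff(S^{k-1})$.

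\begin{fact}
\label{fct:spheres}
\leavevmode
\begin{enumerate}
\item Every class in $\calM_d$ has a representative supported in any given ball. In particular $\calM_d$ is abelian.
\item If $k \leq 4$ then the inclusion $\GL(k, \RR) \to \calH_k$ is a homotopy equivalence \cite{Smale, Hatcher}. In particular $\calM_d$ is trivial for $d \leq 3$.
\item If $d \geq 5$ then $\calM_d$ is finite \cite{Cerf, KervaireMilnor}.
\end{enumerate}
\end{fact}

The aim of this section is the inductive step.

\begin{theorem}
\label{thrm:step}
Suppose that $\calM_{N-1}$ and $\calM_{N-2}$ are finitely generated. Then $G_N$ is generated by $G_{N-1}$ and finitely many further elements.
\end{theorem}

Give the homogeneous Lipschitz maps $\RR^N \to \RR^N$ the norm $\|F\| = \operatorname{ess\,sup} |DF|$. Let $V$ be the closure of the rational piecewise linear maps and let $\calD \subset V$ be the set of orientation-preserving bi-Lipschitz homeomorphisms. If $F \in \calD$ and $|DF^{-1}| \leq c$ almost everywhere then $F^{-1}$ is $c$-Lipschitz, and so the open ball of radius $1/c$ about $F$ lies in $\calD$. This has two consequences.

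\begin{fact}
\label{fct:banach}
\leavevmode
\begin{enumerate}
\item A path $F_t$ in $V$ that starts in $\calD$, and along which $|DF_t^{-1}|$ is uniformly essentially bounded, stays in $\calD$.
\item The set $\calD$ is open and $P_N^+$ is dense in it. So, by Proposition~\ref{prop:rounding}(3), $\chi$ extends to a locally constant function on $\calD$. This satisfies $\chi(F \circ p) = \chi(F) \chi(p)$ for $p \in P_N^+$.
\end{enumerate}
\end{fact}

\subsection{Adapted maps}

Fix a fan $\Sigma$ and a cone $\sigma$ of dimension $m \geq 1$ and codimension $k$. We write points of $\RR^N$ as $(s, y)$. Here $s = (s_1, \ldots, s_m)$ lies in $\spn \sigma$, with $\sigma$ as the positive orthant, and $y$ lies in the orthogonal complement, which we identify rationally with $\RR^k$. A \emph{lens} about $\sigma$ is a set of the form
\[ \{ (s, y) : |y| < \delta \min_i s_i \}. \]
On a thin lens the Courant functions of the rays of $\sigma$ exceed all of the others. So it lies in the open star of $\sigma$, and thin lenses about two cones are disjoint unless one is a face of the other.

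\begin{definition}
A homogeneous Lipschitz map $F \colon \RR^N \to \RR^N$ is \emph{adapted} to a subfan $X \subseteq \Sigma$ if it is smooth off $X$ and, for each non-zero cone $\sigma \in X$, on some lens about $\sigma$ we have
\[ F(s, y) = L s + \phi_\sigma(y) \]
where $L$ is linear and $\phi_\sigma \colon \RR^k \to \RR^N$ is homogeneous.
\end{definition}

For example, a map that is linear on each cone of $\Sigma$ is adapted to any subfan containing all of the ridges.

Call a function \emph{tame} if locally it is a limit of rational piecewise affine functions, with the values and the derivatives both converging uniformly. A function that is smooth on each closed simplex of a finite rational triangulation is such a limit globally, by Whitehead's secant approximation \cite{Whitehead}. We may multiply local approximations by a fixed smooth partition of unity and then use secant approximation again. This shows that a compactly supported tame function is a limit of compactly supported rational piecewise affine ones. Working near the boundary of a cube, it also shows that a homogeneous map which is tame away from the origin is a limit of rational piecewise linear ones.

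\begin{lemma}
\label{lem:tame}
Adapted maps lie in $V$. Furthermore, if $f \in \calH_N^+$ then $F \mapsto f \circ F$ is a continuous map from $\calD$ to $\calD$.
\end{lemma}

\begin{proof}
We show that each $\phi_\sigma$ is tame, by downward induction on $\dim \sigma$. Given $y \neq 0$, choose $s$ such that $(s, y)$ lies in the lens. Near this point $F$ is either smooth or is described by $\phi_\tau$ for a larger cone $\tau$. So $\phi_\sigma$ is tame away from the origin and hence, being homogeneous, everywhere. Thus $F$ is tame away from the origin and so lies in $V$.

The map $F \mapsto f \circ F$ is continuous in norm since $Df$ is uniformly continuous on the sphere. It sends $P_N^+$ to piecewise smooth maps, which lie in $V$.
\end{proof}

\subsection{Fillings}

Suppose that $F \in \calD$ is adapted to $X$ and that $\sigma \in X$. Let $\pi$ be the projection from $\RR^N$ to $\RR^N / L(\spn \sigma) \cong \RR^k$. The \emph{transverse map} $b_\sigma = \pi \circ \phi_\sigma$ is a bi-Lipschitz homeomorphism of $\RR^k$. If $\sigma$ is maximal in $X$ then $b_\sigma \in \calH_k$.

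\begin{definition}
Suppose that $\sigma$ is maximal in $X$ and that $k \geq 1$. A \emph{filling} of $\sigma$ is a smooth map $\Phi \colon \RR^k \to \RR^N$ that is linear near the origin and equals $\phi_\sigma$ off a compact set, such that $\pi \circ \Phi$ is a diffeomorphism.
\end{definition}

For example, suppose that $b_\sigma$ is isotopic in $\calH_k$ to a linear map. Then there is a smooth family of homogeneous maps $\phi^r \colon \RR^k \to \RR^N$, for $r \in [0, 1]$, such that $\phi^0$ is linear, $\phi^1 = \phi_\sigma$ and $\pi \circ \phi^r \in \calH_k$. Choose a smooth function $\kappa \colon \RR^k \to [0, 1]$ that is zero near the origin, is one off the unit ball and satisfies $|z| \, |d\kappa(z)| \leq \eta$. Put $\Phi(z) = \phi^{\kappa(z)}(z)$. Then
\begin{equation}
\label{eq:radial}
D\Phi(z) = (D\phi^{r})(z) + O(\eta) \qquad \textrm{where $r = \kappa(z)$.}
\end{equation}
So for small $\eta$ the map $\pi \circ \Phi$ is a proper local diffeomorphism of $\RR^k$, and hence $\Phi$ is a filling. We call such fillings \emph{radial}.

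To insert a filling we need a smooth version of $\min_i s_i$. Let $\rho(s)$ be the expected value of $\min_i \theta_i s_i$, where the $\theta_i$ are independent random variables with a common smooth density supported in $[1, 1 + \epsilon]$ and $\epsilon \leq 1$. On the open orthant $\rho$ is smooth and homogeneous, has derivative bounded independently of $\epsilon$, and lies between $\min_i s_i$ and $(1 + \epsilon) \min_i s_i$. It does not depend on $s_j$ where $s_j > 2 \min_i s_i$. For small $\delta > 0$ define
\[ F'(s, y) = L s + \delta \rho(s) \, \Phi(z), \qquad z = \frac{y}{\delta \rho(s)} \]
on the lens about $\sigma$, and $F' = F$ elsewhere. Then $F' = F$ off a lens of thickness $O(\delta)$. By Euler's identity $\Phi(z) - D\Phi(z) z$ has compact support, and so on the lens
\begin{equation}
\label{eq:derivative}
DF'(s, y) = \bigl( L, \; D\Phi(z) \bigr) + O(\delta).
\end{equation}

\begin{lemma}
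\label{lem:fill}
Suppose that $\Phi$ is radial or that $m \geq 2$. If $\epsilon$ and then $\delta$ are small enough then $F'$ lies in $\calD$, is adapted to $X - \{\sigma\}$ and satisfies $\chi(F') = \chi(F)$. If $\Phi$ is radial then $F'$ is joined to $F$ by a path in $\calD$.
\end{lemma}

\begin{proof}
The map $F'$ is smooth on the lens about $\sigma$, and equals $F$ on thin lenses about the cones of $X$ that are not faces of $\sigma$. On a thin lens about a proper face $\sigma'$ of $\sigma$, the difference $F' - F$ is homogeneous and does not depend on the coordinates $s_i$ belonging to $\sigma'$. So $F'$ is adapted to $X - \{\sigma\}$, and lies in $V$ by Lemma~\ref{lem:tame}.

Suppose that $\Phi$ is radial. Replacing $\kappa$ by $1 - t + t \kappa$ gives a path from $F$ to $F'$ of maps adapted to $X$. By \eqref{eq:radial} and \eqref{eq:derivative} their derivatives are uniformly invertible. So this path lies in $\calD$ by Fact~\ref{fct:banach}(1).

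Now suppose that $m \geq 2$. Put $B = \pi \circ \Phi$ and $u = b_\sigma^{-1} \circ B$. Then $u$ is a bi-Lipschitz homeomorphism of $\RR^k$ that is the identity off a compact set, homogeneous near the origin and smooth elsewhere. So it is tame. Choose a compactly supported rational piecewise affine homeomorphism $u'$ with $u'(0) = 0$ whose derivative is uniformly close to that of $u$. Then $|u'(z) - u(z)|$ is small compared with $|u(z)|$. Since $Db_\sigma$ is continuous away from the origin and constant along rays, $D(b_\sigma \circ u')$ is uniformly close to $DB$.

Choose a rational number $\delta'$ with $\delta \leq \delta' \leq (1 + \epsilon) \delta$ and put $r = \delta' \min_i s_i$. Define $a \in P_N^+$ by
\[ a(s, y) = \bigl( s, \; r \, u'(y / r) \bigr) \quad \textrm{when $r > 0$} \]
and as the identity otherwise. In the piecewise linear coordinates
\[ (\pm(s_2 - s_1), s_3 - s_1, \ldots, s_m - s_1, r, y), \]
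with the sign chosen to preserve orientation, the map $a$ involves only $(r, y)$. As $m \geq 2$ it is therefore conjugate in $P_N^+$ to an element of $P_{N-1}^+$. Hence $\chi(F \circ a) = \chi(F)$ by Proposition~\ref{prop:rounding}(2).

On the lens $F \circ a(s, y) = Ls + r \, \phi_\sigma(u'(y / r))$, and $y / r$ differs from $z$ by a scalar factor $1 + O(\epsilon)$. So $D(F \circ a)$ and $DF'$ both have the block form
\[ \begin{pmatrix} L & * \\ 0 & DB(z) + E \end{pmatrix} + O(\delta). \]
Here the block $*$ is bounded and $E$ is as small as we like, provided that $\epsilon$ is small and $u'$ is close to $u$. So for small $\delta$ all convex combinations of these two derivatives are uniformly invertible. By Fact~\ref{fct:banach}(1) the segment from $F \circ a$ to $F'$ lies in $\calD$, and so $\chi(F') = \chi(F)$.
\end{proof}

\subsection{Collapses}

A filling of $\sigma$ exists only when the diffeomorphism of $S^{k-1}$ given by $b_\sigma$ extends over the disc. We avoid this obstruction by removing cones in pairs.

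\begin{lemma}
\label{lem:collapse}
Suppose that $F \in \calD$ is adapted to $X$ and that $X'$ is obtained from $X$ by an elementary collapse. Then there is an $F'' \in \calD$ adapted to $X'$ with $\chi(F'') = \chi(F)$.
\end{lemma}

\begin{proof}
Suppose that we remove the maximal cone $\tau$ and its free face $\sigma \neq 0$, and let $k$ be the codimension of $\sigma$. If $k = 1$ then $\tau$ is a facet, so $F$ is already adapted to $X - \{\tau\}$. As $b_\sigma \in \calH_1$ is isotopic to a linear map, we may remove $\sigma$ using a radial filling. So suppose that $k \geq 2$.

We first show that $\tau$ has a filling. The map $b_\sigma$ is a diffeomorphism off the ray determined by $\tau$. Near this ray, in suitable linear coordinates $(t, y) \in \RR \times \RR^{k-1}$, it has the form
\[ b_\sigma(t, y) = (t + \alpha(y), b_\tau(y)). \]
So it induces a homeomorphism of $S^{k-1}$ that is a diffeomorphism off the pole and that, near the pole, permutes the meridians as $b_\tau$ permutes the rays of $\RR^{k-1}$. By stereographic projection from the pole we obtain a diffeomorphism $\beta$ of $\RR^{k-1}$ such that, off a compact set, $b_\tau^{-1} \circ \beta$ preserves each ray. By interpolating along the rays with a small multiple of the identity we find a diffeomorphism $\gamma$ of $\RR^{k-1}$ that equals $b_\tau^{-1} \circ \beta$ off a compact set. Then $\beta \circ \gamma^{-1}$ is a diffeomorphism that equals $b_\tau$ off a compact set. After a compactly supported isotopy it is also linear near the origin. The remaining components of $\phi_\tau$ can be smoothed by a cut-off function, and so we obtain a filling $\Phi$ of $\tau$.

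Insert $\Phi$ to obtain $F'$, adapted to $X - \{\tau\}$. On a thin lens about $\sigma$ we have $\delta \rho = c t$ for a small constant $c$, where $t > 0$. The new transverse map $b'_\sigma \in \calH_k$ depends on $\epsilon$ and $\delta$ only through $c$, and does so continuously. So its isotopy class depends only on $\Phi$.

Now suppose that $w$ is a diffeomorphism of $\RR^{k-1}$ with compact support missing the origin. Then $\Phi \circ w$ is another filling of $\tau$. Using it replaces $b'_\sigma$ with $b'_\sigma \circ \hat{w}$, where $\hat{w}(t, y) = (t, c t \, w(y / c t))$ for $t > 0$ and $\hat{w}$ is the identity otherwise. By Fact~\ref{fct:spheres}(1) every class in $\calM_{k-1}$ is represented by some $\hat{w}$. So we may choose the filling of $\tau$ such that $b'_\sigma$ is isotopic to a linear map. Since $\dim \tau \geq 2$ we have $\chi(F') = \chi(F)$ by Lemma~\ref{lem:fill}. We now remove $\sigma$ using a radial filling.
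\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:step}]
By Lemma~\ref{lem:one_shear} it is enough to show that $G_N^+ / R$ is finitely generated. By Proposition~\ref{prop:rounding}(1) this group is $\chi(P_N^+)$.

Let $\ell$ be the ray through $e_1$, and let $\calE$ be the set of $F \in \calD$ that are adapted to $\ell$ and fix $e_1$. Near $\ell$ these have the form $(s, y) \mapsto (s + \alpha(y), b(y))$, so $\calE$ is a group.

Suppose that $p \in P_N^+$ is linear on a polytopal fan. It is adapted to the complement of an open facet, which collapses to a ray. By Lemma~\ref{lem:collapse} we have $\chi(p) = \chi(F)$ for some $F$ adapted to this ray. As $\GL^+(N, \RR)$ is connected, $\chi(F)$ is unchanged if we compose $F$ with a rational matrix on the right and a real matrix on the left, both of positive determinant. So we may take $F \in \calE$. Hence $G_N^+ / R = \chi(\calE)$.

Next, $\chi$ is a homomorphism on $\calE$. Given $F, F' \in \calE$, choose $p \in P_N^+$ fixing $e_1$ with $\|p - F'\|$ small. Then $|p(x) - F'(x)|$ is small compared with $\dist(F'(x), \ell)$. On a lens about $\ell$ the derivative $DF$ depends only on the direction of $y$, and off a thinner lens it is uniformly continuous on the sphere. So $\|F \circ p - F \circ F'\|$ is small. Thus
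\[ \chi(F \circ F') = \chi(F \circ p) = \chi(F) \chi(p) = \chi(F) \chi(F'). \]
Similarly, by Lemma~\ref{lem:tame}, $\chi$ is a homomorphism on $\calH_N^+$. As it is locally constant, $\chi(\calH_N^+)$ is a quotient of $\calM_{N-1}$ and so is finitely generated.

Finally, the transverse map at $\ell$ gives a homomorphism $\calE \to \calM_{N-2}$. Its image is a subgroup of a finitely generated abelian group, and so is generated by the images of finitely many $F_i \in \calE$. If $F$ lies in its kernel then $\ell$ has a radial filling, and so $\chi(F) \in \chi(\calH_N^+)$. Hence $G_N^+ / R$ is generated by $\chi(\calH_N^+)$ and the $\chi(F_i)$.
\end{proof}

\section{Lower bounds}
\label{sec:lower_bounds}

In this section we show that the hypothesis on $\calM_4$ cannot be avoided. The first step is that finite generation passes down in dimension.

\begin{lemma}
\label{lem:descent}
If $G_N$ is finitely generated then so is $G_{N-1}$.
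\end{lemma}

\begin{proof}
For every primitive $v \in \ZZ^N$ fix an identification of $\ZZ^N / \ZZ v$ with $\ZZ^{N-1}$, using the standard one for $e_1$. For $g \in G_N$, the one-sided directional derivative of $g$ at $v$ induces a map $\RR^N / \RR v \to \RR^N / \RR g(v)$, and so an element $g_v \in G_{N-1}$. These satisfy the chain rule $(g g')_v = g_{g'(v)} \, g'_v$. Every element of $G_{N-1}$ is of the form $g_{e_1}$. So it is enough to show that, for fixed $g$, all of the $g_v$ lie in a finitely generated subgroup.

Suppose that $v$ lies in the interior of a cone $\sigma$ near which $g$ has the form \eqref{eq:germ}. Up to multiplication by $\GL(N-1, \ZZ)$ on both sides, $g_v$ is $(\bar{s}, y) \mapsto (\bar{s} + Q \alpha(y), b(y))$ for some integer matrix $Q$. So it lies in the group generated by $\GL(N-1, \ZZ)$, by $b$ and, when $\dim \sigma \geq 2$, by the shears defined by the coordinates of $\alpha$. There are only finitely many cones $\sigma$.
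\end{proof}

\begin{lemma}
\label{lem:components}
If $N = 5$ then the inclusion $\calH_5^+ \to \calD$ induces a bijection on path components.
\end{lemma}

\begin{proof}
Every component of $\calD$ contains some $p \in P_5^+$. Remove the non-zero cones of its fan in order of decreasing dimension. They have codimension at most four, so by Fact~\ref{fct:spheres}(2) radial fillings always exist. By Lemma~\ref{lem:fill} this joins $p$ to an element of $\calH_5^+$.

For injectivity, suppose that $f_0, f_1 \in \calH_5^+$ lie in the same component of $\calD$. Let $c$ be an upper bound for $|Df_0^{-1}|$ and $|Df_1^{-1}|$. There is a polygonal path $F_t$ in $\calD$ with vertices in $P_5^+$ such that
\begin{equation}
\label{eq:close}
\|F_i - f_i\| < 1/c \quad \textrm{for $i = 0, 1$.}
\end{equation}
We parametrise it smoothly. All of the $F_t$ are linear on a single fan. We remove its cones as before, now for all $t$ at once, keeping the family smooth in $t$ and preserving \eqref{eq:close}.

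Suppose that $\sigma$ is the next cone, of codimension $k$ with $1 \leq k \leq 4$, and that on a lens $F_t(s, y) = L_t s + \phi_t(y)$. Fix $z_0 \neq 0$. For $i = 0, 1$ put
\[ \phi_i^r = r \phi_i + (1 - r) D\phi_i(z_0). \]
If $s$ is in the interior of $\sigma$ and $z \neq 0$ then $(L_i, D\phi_i(z)) = DF_i(s, \lambda z)$ for all small $\lambda > 0$. So this matrix is within $\|F_i - f_i\|$ of $Df_i(s, 0)$. By convexity,
\begin{equation}
\label{eq:convex}
\bigl| (L_i, D\phi_i^r(z)) - Df_i(s, 0) \bigr| \leq \|F_i - f_i\|
\end{equation}
for all $r$. In particular these matrices are invertible. So the transverse maps of the $\phi_i^r$ are local diffeomorphisms away from the origin. As they are homotopic through such maps to an element of $\calH_k$, they lie in $\calH_k$.

Identify the spaces $\RR^5 / L_t(\spn \sigma)$ with $\RR^k$, smoothly in $t$. The transverse maps of $\phi_0^r$, of $\phi_t$ and of $\phi_1^r$ together form a path in $\calH_k$ with both ends in $\GL(k, \RR)$. By Fact~\ref{fct:spheres}(2) it is homotopic into $\GL(k, \RR)$ relative to its ends. The remaining components of these maps take values in a vector space and are unconstrained. So we obtain a smooth family $\phi_t^r$, extending the given ones, in which $\phi_t^0$ is linear, $\phi_t^1 = \phi_t$ and every transverse map lies in $\calH_k$.

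Insert the resulting radial fillings. By compactness we may use the same $\kappa$, $\rho$ and $\delta$ for all $t$. Where $F_i$ is changed we have $Df_i(s, y) = Df_i(s, 0) + O(\delta)$. So \eqref{eq:radial}, \eqref{eq:derivative} and \eqref{eq:convex} give $\|F'_i - f_i\| \leq \|F_i - f_i\| + O(\eta + \delta)$. Thus \eqref{eq:close} is preserved when $\eta$ and $\delta$ are small.

Once all of the cones have been removed, $F_t$ is a path in $\calH_5^+$. By \eqref{eq:close} the segment from $F_i$ to $f_i$ also lies in $\calH_5^+$. Hence $f_0$ and $f_1$ are isotopic.
\end{proof}

\begin{proposition}
\label{prop:lower}
If $G_N$ is finitely generated for some $N \geq 5$ then so is $\calM_4$.
\end{proposition}

\begin{proof}
For $p \in P_5^+$ let $\mu(p) \in \calM_4$ be the class of a smooth map in the same component of $\calD$. By Lemma~\ref{lem:components} this is well defined, and it is onto since $P_5^+$ is dense in $\calD$. Suppose that $p$ and $q$ are joined to the smooth maps $f$ and $f'$ respectively. Then $p \circ q$ is joined to $f \circ q$, which is joined to $f \circ f'$ by Lemma~\ref{lem:tame}. So $\mu$ is a homomorphism. By Lemma~\ref{lem:image} it maps $G_5^+$ onto $\calM_4$. By Lemma~\ref{lem:descent} the group $G_5$ is finitely generated, and hence so is its index two subgroup $G_5^+$.
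\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:general}]
Part (1) follows from Theorem~\ref{thrm:step} and Fact~\ref{fct:spheres}. If $\calM_4$ is finitely generated then Theorem~\ref{thrm:step} applies for every $N \geq 3$. As $G_2^+$ is Thompson's group $T$, which is finitely generated \cite{CFP}, so is every $G_N$. The converse is Proposition~\ref{prop:lower}.
\end{proof}

\section{Surfaces}
\label{sec:surfaces}

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
Let $N = 6g - 6 + 2p$, so that $N \geq 6$. Dehn--Thurston coordinates, or equivalently the standard train tracks of a pants decomposition, divide $\ML(S)$ into finitely many rational cones whose lattice points are the multicurves. They also show that $\PML(S)$ is a PL sphere of dimension $N - 1$ \cite{PennerHarer}. Choose a unimodular subdivision of these cones. By Lemma~\ref{lem:disc}(1) the space $\ML(S)$ is integrally homeomorphic to $\RR^N$. So the group in question is isomorphic to $G_N$, and Theorem~\ref{thrm:general}(2) applies.
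\end{proof}

The same identification settles the remaining surfaces. If $3g - 3 + p$ is one or two then $N \leq 4$, and the group is finitely generated by Theorem~\ref{thrm:general}(1).

Mapping classes also preserve Thurston's symplectic form on $\ML(S)$. Our arguments do not respect this form, and we do not know whether the subgroup of $G_N$ preserving it is finitely generated.

\end{document}
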